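\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frr}{\mathfrak{r}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frgl}{\mathfrak{gl}}
\newcommand{\frsl}{\mathfrak{sl}}
\newcommand{\frso}{\mathfrak{so}}
\newcommand{\frsp}{\mathfrak{sp}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\psq}{\mathfrak{psq}}
\newcommand{\spe}{\mathfrak{spe}}
\newcommand{\subo}{_{\bar 0}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
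\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Simple algebraic Lie superalgebras in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The finite dimensional simple Lie superalgebras whose even inner derivations
are tangent to automorphisms are classified over algebraically closed fields of
odd characteristic. These are precisely the simple Lie superalgebras that occur
as composition factors in the Lie superalgebras of algebraic supergroups. Apart
from the analogues of those in Kac's list, there are exactly two in
characteristic $5$ and eleven in characteristic $3$.
\end{abstract}

\maketitle

\section{Introduction}

The finite dimensional simple Lie superalgebras over an algebraically closed
field of characteristic $0$ were classified by Kac \cite{Kac77}. Those with
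reductive even part were also obtained in \cite{SNR76}. In characteristic $p>2$
the corresponding problem has been solved for unital Jordan superalgebras
\cite{MZ01,RZ03}, but for Lie superalgebras there is only a conjectural answer
\cite{Lei07}.

Modular examples of two quite different kinds are known. Those of the first
kind are built on truncated polynomials. The Cheng-Kac superalgebras are among
them, and their inner derivations, computed by Barreiro, Elduque and
Mart\'{\i}nez \cite{BEM11}, cannot all be integrated to automorphisms. Those of
the second kind are governed by an algebraic group. They include the
superalgebras discovered in characteristics $3$ and $5$ by Elduque, by Cunha and
Elduque, and by Bouarroudj, Grozman and Leites \cite{Eld06,Eld07,CE07,BGL09}.

We will call a Lie superalgebra \emph{algebraic} if its even inner derivations
are tangent to its group of automorphisms. For simple Lie algebras and $p>3$,
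this is the condition that separates the classical algebras from those of Cartan
or Melikyan type. For simple Lie superalgebras, it singles out the building
blocks of algebraic supergroups.

Supergroups attached to Kac's list were constructed in \cite{FG12,Gav14}, and
the structure of supergroups in odd characteristic, with further examples, is
studied in \cite{GZ16,BZ25}. The closest classification known to us is the
computer assisted one in \cite{BGL09}. It assumes the existence of a Cartan
matrix, and this already excludes several series in characteristic $0$.

Here the simple algebraic Lie superalgebras will be classified in every odd
characteristic (Theorem \ref{th:main}). For $p>5$ they are the analogues of
those in Kac's list, the Cartan series included. For $p=5$ there are two more.
For $p=3$ the superalgebras $G(3)$ and $F(4)$ disappear and there are eleven
more. Thus no exceptional superalgebra of the second kind remains to be found.
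Neither a Cartan matrix, nor an invariant form, nor the reductivity of the even
part is assumed. From \cite{BGL09} and the related papers we use only the
existence of the examples. The superalgebras that are not algebraic are not
classified here.

The division into cases, and the idea of bracketing a highest with a lowest
weight vector, come from \cite{Kac77,SNR76}, and the use of prolongations goes
back to \cite{GS64}. The arguments with Killing forms and complete reducibility
are not available in characteristic $p$. They will be replaced by divisibility
conditions on the depths of the weights of the odd part, and the exceptional
superalgebras will appear as the solutions of these conditions.

\section{Preliminaries}

The ground field $\bF$ is algebraically closed of characteristic $p\geq 3$. Lie
superalgebras are finite dimensional and satisfy $[[x,x],x]=0$ for odd $x$.
Algebraic groups are reduced, and their modules are rational.

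\subsection{Integrating groups}
Let $\frg=\frg\subo\oplus V$ be a simple Lie superalgebra with odd part
$V\neq 0$. Then $[V,V]=\frg\subo$, $[\frg\subo,V]=V$, and $\frg\subo$ acts
faithfully on $V$. So we may regard $\frg\subo$ as a subalgebra of $\frgl(V)$,
and $\Aut\frg$ as a closed subgroup of $GL(V)$. An \emph{integrating group} is a
closed connected subgroup $G$ of $\Aut\frg$ with $\frg\subo\subseteq\Lie G$.
Thus $\frg$ is algebraic if and only if it has an integrating group.

Any proper $\frg\subo$-submodule $U$ of $V$ defines a filtration
\[
\frg_{(-1)}=\frg,\quad \frg_{(0)}=\frg\subo\oplus U,\quad
\frg_{(i+1)}=\{y\in\frg_{(i)}: [y,\frg]\subseteq\frg_{(i)}\}\quad (i\geq 0).
\]
It ends in $0$ by simplicity, and $U\subseteq\frg_{(1)}$. Write
$\gr\frg=\bigoplus_{i\geq -1}\frg^i$ and $E=\frg^{-1}=V/U$. Then $\frg^i$ has the
parity of $i$, and for $i\geq 0$ it embeds in $\Hom(E,\frg^{i-1})$ by means of
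$y(a)=[y,a]$. Since $[E,E]=0$ in $\gr\frg$,
\begin{equation}\label{eq:skew}
y(a)(a)=0\qquad (y\in\frg^i,\ i\geq 1,\ a\in E).
\end{equation}
Hence $\gr\frg$ is a graded subalgebra of
$\Der\Lambda(E^*)=\bigoplus_i\Lambda^{i+1}E^*\otimes E$. If $\frg^i=0$, then
$\frg_{(i)}=0$. In particular, $\frg^1\neq 0$ if $U\neq 0$.

The first part of the next result is known \cite{SNR76,Sch79}.

\begin{proposition}\label{pr:basic}
With $\frg$ as above:
\begin{enumerate}
\item If $V=U+U'$ for proper $\frg\subo$-submodules $U$ and $U'$, then the sum
is direct, $U$ and $U'$ are irreducible, and $[U,U]=[U',U']=0$.
\item If $\frg$ is algebraic, then either $V$ is an irreducible
$\frg\subo$-module, or $V$ is a reducible module for some integrating group.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $U^1=U$ and $U^{n+1}=[U,U^n]$, and similarly for $U'$. Then
$[U',U^2]\subseteq U\cap U'$, and $[U',U^n]\subseteq U^{n-1}$ for $n\geq 2$. Hence
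$\fra=(U\cap U')+\sum_{n\geq 2}(U^n+U'^n)$ is an ideal. Its even part is the sum
of the ideals $\sum U^{2n}$ and $\sum U'^{2n}$ of $\frg\subo$. These act
nilpotently on $V$, because $U^{2n}\subseteq\frg_{(2)}$, so they annihilate every
irreducible quotient of $V$. As $[\frg\subo,V]=V$, we get $\fra\neq\frg$, so
$\fra=0$. The same argument applies to any proper submodule containing $U$. Thus
$U$ is maximal and $U'$ is irreducible, and (1) follows by symmetry.

For (2), assume that $V$ is irreducible for $G=(\Aut\frg)^\circ$ but not for
$\frg\subo$. The connected group $G$ preserves the socle of the
$\frg\subo$-module $V$ and its isotypic components. So $V=E\otimes M$, with $E$
an irreducible $\frg\subo$-module and $M$ a trivial one. By (1), $\dim M=2$ and
$[a\otimes m,b\otimes m']$ is alternating in $m,m'$, whence $SL(M)\subseteq G$.
Since $G$ normalizes $\End(E)\otimes 1$, we have $G=G_1SL(M)$ with
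$G_1=(G\cap GL(E))^\circ$. As $p\neq 2$, $\Lie G=\Lie G_1\oplus\frsl(M)$, and
$\frg\subo\subseteq\Lie G\cap\frgl(E)=\Lie G_1$. Hence $G_1$ is an integrating
group, and it acts reducibly on $V$.
\end{proof}

\subsection{Weights}
Let $R\subseteq GL(E)$ be a closed connected irreducible subgroup. It is
reductive. Put $\frr=\Lie R$, and fix a maximal torus $T$ and opposite Borel
subgroups $B,B^-$ containing it. Denote by $\Phi$ the root system, by $e_\alpha$
the root vectors, and by $w_0$ the longest element of the Weyl group. The
fundamental weights $\omega_i$ and the coordinates $\epsilon_i$ are those of
Bourbaki. Let $\lambda$ be the highest weight of $E=L(\lambda)$, and let $v$ and
$v'$ be a highest and a lowest weight vector.

A \emph{factor} is a simple normal subgroup of $R$, or the corresponding
component of $\Phi$. The component $\lambda_j$ of $\lambda$ on each factor is
nonzero, and $E=\bigotimes L(\lambda_j)$. The \emph{level} of a factor with
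highest root $\theta$ is $\langle\lambda,\theta^\vee\rangle$. Recall that
$|\langle\alpha,\theta^\vee\rangle|\leq 1$ for any root $\alpha\neq\pm\theta$.
Two weights will be called \emph{close} if their difference is in
$\Phi\cup\{0\}$.

The following facts will be used (see \cite{Jan03} for the general theory).

\begin{itemize}
\item[(W1)] If a module $M$ is generated by a $B$-eigenvector $u$, and a module
$M'$ by a $B^-$-eigenvector $u'$, then $u\otimes u'$ generates $M\otimes M'$.
Indeed, the submodule that it generates contains $u\otimes M'$.

\item[(W2)] If $E$ is irreducible for $\frr$, then $\lambda$ is restricted, by
Steinberg's tensor product theorem. If $\lambda$ is restricted, then $E$ has the
same weights as the Weyl module. In particular, if $\nu$ is a weight, then so is
$\nu-i\alpha$ for $\alpha\in\Phi$ and $0\leq i\leq\langle\nu,\alpha^\vee\rangle$.

\item[(W3)] There are no nonsplit extensions between irreducible modules whose
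Weyl modules are irreducible. This applies to the zero weight, to the minuscule
weights, and to $2\omega_1$ and its dual in type $A$.
\end{itemize}

The second assertion in (W2) is Premet's theorem \cite{Pre88}, except for $G_2$
with $p=3$. In that case
$L(a\omega_1+b\omega_2)=L(a\omega_1)\otimes L(b\omega_2)$, and the short root
vectors annihilate the second factor \cite{Ste63}. As $\frr\subseteq\frgl(E)$, we
must have $a\neq 0$. Let $X$ (respectively $Y$) consist of $0$ and the short
(respectively long) roots. The weights of the two factors are the sums of $a$
elements of $X$ and the sums of $b$ elements of $Y$. Since $X+X\subseteq X+Y$, no
weight of the Weyl module is missing.

On a factor of level one, $\lambda_j$ is a fundamental weight $\omega_i$. Call
$\alpha_i$ the \emph{marked} root, and let $m_j$ be its coefficient in the
highest root. The \emph{depth} $d_j(\nu)$ of a weight $\nu$ is the coefficient of
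the marked root in $\lambda-\nu$. By (W2) it takes all the integer values from
$0$ to $N_j=d_j(w_0\lambda)$. The possibilities are given in Table
\ref{ta:level}. The subindex $j$ will be omitted if there is only one factor.

\begin{table}[ht]
\[
\begin{array}{l|l|c|c|l|l}
\text{type}&\text{weight}&m&N&\text{self-dual}&\text{symplectic}\\ \hline
A_n&\omega_i&1&\min(i,n+1-i)&n+1=2i&i\ \text{odd}\\
B_n,\ D_n&\omega_1&1&2&\text{yes}&\text{no}\\
B_n\ (n\geq 3)&\omega_n&2&n&\text{yes}&n\equiv 1,2\ (4)\\
C_n&\omega_i\ (i<n)&2&2i&\text{yes}&i\ \text{odd}\\
C_n\ (n\geq 3)&\omega_n&1&n&\text{yes}&n\ \text{odd}\\
D_n&\omega_{n-1},\omega_n&1&\lfloor n/2\rfloor&n\ \text{even}&n\equiv 2\ (4)\\
E_6&\omega_1,\omega_6&1&2&\text{no}&\\
E_7&\omega_7&1&3&\text{yes}&\text{yes}\\
F_4&\omega_4&2&4&\text{yes}&\text{no}\\
G_2&\omega_1&3&4&\text{yes}&\text{no}
\end{array}
\]
\caption{Weights of level one.}\label{ta:level}
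\end{table}

The elements $h\in\Lie T$ that will arise satisfy
\begin{equation}\label{eq:h}
\lambda(h)=0,\qquad \alpha(h)=0\ \text{for any simple root }\alpha\perp\lambda .
\end{equation}
If all the levels are one, and $c_j$ denotes the value on $h$ of the $j$th
marked root, then \eqref{eq:h} gives
\begin{equation}\label{eq:depth}
\nu(h)=-\textstyle\sum_j c_jd_j(\nu).
\end{equation}
Note that a weight close to $\lambda$ has at most one nonzero depth, and that
this depth is at most $m_j$.

\section{The examples}\label{se:examples}

The following Lie superalgebras are defined as in characteristic $0$:
\begin{equation}\label{eq:classical}
\begin{gathered}
\psl(m|n)\ \ (1\leq m\leq n,\ n\geq 2),\qquad \osp(m|2n)\ \ (m,n\geq 1),\\
\spe(n),\ \psq(n)\ \ (n\geq 3),\qquad D(2,1;\alpha)\ \ (\alpha\neq 0,-1),\\
G(3),\ F(4)\ \ (p>3).
\end{gathered}
\end{equation}
Here $\psl(m|n)$ is the quotient of $\frsl(m|n)$ by its center, which is nonzero
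if $p$ divides $n-m$. The periplectic superalgebra $\spe(n)$ has even part
$\frsl_n$ and odd part $S^2\bF^n\oplus(\Lambda^2\bF^n)^*$. The superalgebra
$\psq(n)$ has even part $\frgl_n/\bF 1$ and odd part $\frsl_n$, with
$[a,b]=ab+ba$ for odd $a,b$.

Let $\Lambda$ be the Grassmann algebra on $\xi_1,\dots,\xi_n$, and let
$W(n)=\Der\Lambda$. The differential forms are the elements of
$\Lambda\otimes\bF[d\xi_1,\dots,d\xi_n]$. They constitute a Koszul complex, so
closed forms of positive degree are exact. Let $S(n)$ and $\tilde S(n)$ be the
stabilizers in $W(n)$ of the volume forms $\mathrm{vol}$ and
$(1+\xi_1\cdots\xi_n)\mathrm{vol}$. The stabilizer of
$\varpi_0=\sum(d\xi_i)^2$ is $\Lambda/\bF 1$ with the Poisson bracket. Its derived
superalgebra $H(n)$ is spanned by the monomials of degrees $1,\dots,n-1$. The
Cartan series are
\begin{equation}\label{eq:cartan}
W(n)\ (n\geq 2),\quad S(n)\ (n\geq 3),\quad \tilde S(n)\ (n\geq 4\ \text{even}),
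\quad H(n)\ (n\geq 4).
\end{equation}

Finally, Table \ref{ta:exc} lists thirteen simple Lie superalgebras constructed
in \cite{Eld06,Eld07,CE07,BGL09}; see also \cite{Eld09}. In each case the even
part is the image in $\frgl(V)$ of the Lie algebra of the simply connected group
of the given type. The names are those of \cite{BGL09}, except that
$\frg(2,3)$, $\frg(2,6)$ and $\frg(3,3)$ stand here for the simple subquotients.

\begin{table}[ht]
\[
\begin{array}{c|l|l|l|r}
p&\frg&\text{type}&V&\text{dimension}\\ \hline
5&\mathfrak{brj}(2;5)&C_2&L(\omega_1+\omega_2)&10|12\\
5&\mathfrak{el}(5;5)&B_5&L(\omega_5)&55|32\\ \hline
3&\frg(1,6)&C_3&L(\omega_3)&21|14\\
3&\frg(2,6)&A_5&L(\omega_3)&34|20\\
3&\frg(3,6)&C_4&L(\omega_3)&36|40\\
3&\frg(4,6)&D_6&L(\omega_6)&66|32\\
3&\frg(6,6)&B_6&L(\omega_6)&78|64\\
3&\frg(8,6)&E_7&L(\omega_7)&133|56\\
3&\frg(2,3)&A_2\times A_1&L(\omega_1+\omega_2)\otimes\bF^2&10|14\\
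3&\frg(4,3)&C_3\times A_1&L(\omega_2)\otimes\bF^2&24|26\\
3&\mathfrak{el}(5;3)&B_4\times A_1&L(\omega_4)\otimes\bF^2&39|32\\
3&\frg(8,3)&F_4\times A_1&L(\omega_4)\otimes\bF^2&55|50\\
3&\frg(3,3)&B_3&L(\omega_3)\oplus L(\omega_3)&21|16
\end{array}
\]
\caption{The exceptions in characteristics $5$ and $3$.}\label{ta:exc}
\end{table}

\begin{proposition}\label{pr:exist}
The Lie superalgebras in \eqref{eq:classical}, \eqref{eq:cartan} and Table
\ref{ta:exc} are simple and algebraic. For $D(2,1;\alpha)$, $G(3)$, $F(4)$ and
those in the table, the group of the corresponding type acts as an integrating
group. Moreover, $\frg(2,3)$ has an integrating group of type $G_2\times A_1$.
\end{proposition}
\begin{proof}
The simplicity of the superalgebras in the table is proved in the references
above. For the others the usual verification works. Only $\psq(n)$ with $p\mid n$
is different, since its odd part is reducible. In that case a nonzero ideal
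contains the odd identity matrix, hence the even traceless matrices, hence the
whole odd part.

The matrix superalgebras are integrated by classical groups acting by
conjugation. The automorphism group of $\Lambda$ has Lie algebra $W(n)\subo$. The
orbit of $\varpi_0$ lies in the space of closed even $2$-forms, and the orbit of
an even volume form lies in the affine space of even volume forms with the same
Berezin integral. In both cases the differential of the orbit map is onto. So
the Lie algebra of the stabilizer is the infinitesimal stabilizer, and the Cartan
series are algebraic.

For the rest, let $R$ be semisimple with $E=L(\lambda)$ self-dual. Let
$\frk\subseteq\frr$ be an $R$-invariant subalgebra which is generated by root
vectors and acts irreducibly on $E$. It suffices to show that any
$\frk$-homomorphism $\phi:E\otimes E\rightarrow\frk$ is $R$-equivariant. As in
(W1), $\phi$ is determined by $\phi(v\otimes v')$. This element is centralized by
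$[e_\alpha,e_{-\alpha}]$ for any $e_\alpha\in\frk$, so it lies in $\Lie T$. Hence
$T$ acts trivially on $\Hom_\frk(E\otimes E,\frk)$, and so does $R$.

For the last assertion, recall that if $p=3$ the short root vectors of $G_2$
generate an ideal isomorphic to $\psl_3$, for which $L(\omega_1)$ is the adjoint
module.
\end{proof}

\section{Superalgebras with irreducible odd part}\label{se:irred}

\subsection{The element $h$}\label{ss:h}
Let $\frg$ be simple, with a reductive integrating group $G$. Assume for the
moment only that $V$ is generated by a highest weight vector $v$ of weight
$\lambda$. Let $v'$ be a lowest weight vector.

By (W1), $h=[v,v']$ generates the $G$-module $\frg\subo$, so it is nonzero. Its
weight $\lambda+w_0\lambda$ lies in $\Phi\cup\{0\}$ and is fixed by $w_0$. Hence
$w_0\lambda=-\lambda$, $G$ is semisimple, and $h\in\Lie T$. If a simple root
$\alpha$ is orthogonal to $\lambda$, then $e_\alpha$ annihilates $v$ and $v'$, so
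$\alpha(h)=0$.

By (W1) again, $h$ determines the bracket $V\otimes V\rightarrow\frgl(V)$, and
rescaling $V$ multiplies $h$ by an arbitrary nonzero scalar. Therefore:
\begin{equation}\label{eq:unique}
\text{$\frg$ is determined by the $G$-module $V$ and the line $\bF h$.}
\end{equation}
In each case below the possible lines $\bF h$ will be found, and then
\eqref{eq:unique} and Proposition \ref{pr:exist} will identify $\frg$.

\subsubsection{}
The only roots divisible by $2$ in the weight lattice are the long roots of the
factors $C_n$ ($n\geq 1$). So if $2\lambda$ is a root, then $G=Sp_{2n}$, $V$ is
the natural module, $\bF h$ is unique, and $\frg\cong\osp(1|2n)$.

Assume from now on that $2\lambda$ is not a root. Then $[v,v]=0$, so
$[h,v]=0$, and $h$ satisfies \eqref{eq:h}.

\subsubsection{}\label{sss:queer}
If $\lambda$ is a root, then $\frg\cong\psq(n)$ for some $n\geq 3$.

Indeed, $G$ is then simple, and $h$ is nonzero on some simple root. Unless the
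type is $A_{n-1}$ with $n\geq 3$, there is only one simple root not orthogonal to
$\lambda$, and its coefficient in $\lambda$ is $1$ or $2$. This contradicts
\eqref{eq:h}. So the type is $A_{n-1}$, and we may take $h=\ad(E_{11}+E_{nn})$.

Now $V$ is the quotient of the Weyl module $\frsl_n$ by a subspace of $\bF 1$. By
(W1), the bracket pulled back to $\frsl_n$ is $(a,b)\mapsto\ad(ab+ba)$. It does
not vanish for $a=1$, so $V=\frsl_n$, and the claim follows.

\subsection{Higher levels}
In the rest of this section $V$ is an irreducible $\frg\subo$-module. Then any
integrating group $G$ is reductive, and (W2) applies.

Each factor has a simple root with $\alpha(h)\neq 0$. Otherwise the factor would
centralize $h$, and hence $\frg\subo$, against Schur's lemma. For a vector $w$
of weight $\nu$, the Jacobi identity reads
\[
\nu(h)w=-[[v,w],v']-[[v',w],v].
\]
Hence we obtain:
\begin{equation}\label{eq:key}
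\text{any weight $\nu$ of $V$ with $\nu(h)\neq 0$ is close to $\lambda$ or to
$-\lambda$.}
\end{equation}

Assume that some factor, with highest root $\theta$, has level $\ell\geq 2$.

\subsubsection{}
If $\theta(h)=0$, then $\frg\cong\psq(n)$.

To see this, let $\alpha$ be a simple root of any factor with $\alpha(h)\neq 0$.
Then $\alpha\neq\theta$ and $\langle\lambda,\alpha^\vee\rangle>0$, so
$\lambda-\alpha-\theta$ is a weight by (W2). It is not close to $\lambda$, so
\eqref{eq:key} gives $\gamma=2\lambda-\alpha-\theta\in\Phi\cup\{0\}$. Also,
\[
\langle\gamma,\theta^\vee\rangle=2\ell-2-\langle\alpha,\theta^\vee\rangle .
\]
If $\alpha\perp\theta$, this forces $\gamma=\theta$, and then $\alpha(h)=0$, a
contradiction. Hence $\langle\alpha,\theta^\vee\rangle=1$ and $\ell=2$.

In particular $G$ is simple. Outside type $A$, only one simple root is not
orthogonal to $\theta$, and it has coefficient $2$ in $\theta$, which contradicts
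$\theta(h)=0$. In type $A_r$ we get $\alpha_1(h)=-\alpha_r(h)\neq 0$. Thus
$\lambda=\omega_1+\omega_r=\theta$, and \ref{sss:queer} applies.

\subsubsection{}
Let now $\theta(h)\neq 0$. By \eqref{eq:key} applied to $\lambda-2\theta$, we have
$\gamma=2(\lambda-\theta)\in\Phi\cup\{0\}$, and $\gamma(h)=-2\theta(h)\neq 0$. So
$\gamma$ is a long root of a factor $C_n$ ($n\geq 1$).

If $\gamma=\theta$, then $p=3$ and $\lambda=3\omega_1$, which is not restricted.
Hence the even number $\langle\gamma,\theta^\vee\rangle=2\ell-4$ is $0$. As
$\lambda=\theta+\gamma/2$ is dominant, only two cases are left.

\subsubsection{}
$G$ is of type $C_n$ with $n\geq 2$, and $\lambda=2\epsilon_1+\epsilon_2$. By
\eqref{eq:h} we may assume $\epsilon_1(h)=1$, $\epsilon_2(h)=-2$ and
$\epsilon_i(h)=0$ for $i\geq 3$. If $n\geq 3$, the weight $\epsilon_1+2\epsilon_3$
violates \eqref{eq:key}, so $n=2$. The weight $2\epsilon_2-\epsilon_1$ is not
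close to $\pm\lambda$, and its value on $h$ is $-5$. Thus $p=5$ and
$\frg\cong\mathfrak{brj}(2;5)$.

\subsubsection{}
$G$ has two factors $G_1$ and $C_n$, and $\lambda=\theta+\epsilon_1$. Here
$\epsilon_1(h)=-\theta(h)$, and $\epsilon_i(h)=0$ for $i\geq 2$. If $G_1=A_1$,
then $\frg\cong\osp(3|2n)$.

Otherwise, let $\alpha\neq\theta$ be a root of $G_1$ with
$\langle\alpha,\theta^\vee\rangle\geq 0$. The weight $\alpha-\epsilon_1$ is not
close to $\pm\lambda$, so $\alpha(h)=-\theta(h)$. This cannot hold for both
$\alpha$ and $-\alpha$, so no root of $G_1$ is orthogonal to $\theta$. Hence
$G_1=A_2$ and $\alpha_1(h)=\alpha_2(h)=-\theta(h)$, which gives $p=3$. If
$n\geq 2$, the weight $\alpha_1+\epsilon_2$ violates \eqref{eq:key}. Thus
$\frg\cong\frg(2,3)$.

\subsection{Level one}
Assume finally that all the levels are one. In \eqref{eq:depth} all the $c_j$
are nonzero, and $2\lambda(h)=0$ gives
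\begin{equation}\label{eq:sum}
\textstyle\sum_j N_jc_j=0 .
\end{equation}

The module $V$ is symplectic. Indeed, let $g\in G$ represent $w_0$, and write
$g^2v=\varepsilon v$. The invariant form satisfies $(gv,v)=\varepsilon(v,gv)$, so
$\varepsilon$ is its sign. Taking $v'=gv$ we get $gh=[gv,g^2v]=\varepsilon h$.
Since $w_0$ changes the sign of the marked roots, $\varepsilon=-1$.

\subsubsection{One factor}
By \eqref{eq:sum}, $p$ divides $N$. By \eqref{eq:key}, $p$ divides every integer
$d$ with $m<d<N-m$. Table \ref{ta:level} leaves the following cases.
\begin{itemize}
\item $m=1$ and $N=p=3$. Then $V$ is $L(\omega_3)$ for $C_3$ or $A_5$, a
half-spin module for $D_6$, or $L(\omega_7)$ for $E_7$. We get $\frg(1,6)$,
$\frg(2,6)$, $\frg(4,6)$ and $\frg(8,6)$.
\item $m=2$ and $N=p=3$. This is the spin module for $B_3$, which is not
symplectic.
\item $m=2$ and $N=p=5$. This is the spin module for $B_5$, and
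$\frg\cong\mathfrak{el}(5;5)$.
\item $m=2$, $N=6$ and $p=3$. Then $V$ is the spin module for $B_6$, or
$L(\omega_3)$ for $C_n$ with $n\geq 4$. In the last case $n=4$, as otherwise the
weight $\epsilon_1+\epsilon_4+\epsilon_5$, of depth $2$, violates \eqref{eq:key}.
We get $\frg(6,6)$ and $\frg(3,6)$.
\end{itemize}

\subsubsection{At least three factors}
With any number of factors, \eqref{eq:key} implies
\begin{equation}\label{eq:tuples}
\textstyle\sum_j c_jd_j=0
\end{equation}
for any tuple of integers $0\leq d_j\leq N_j$ in which at least two entries are
nonzero and at least two are not maximal. With four or more factors this gives
$c_i+c_j=0$ for all $i\neq j$, which is impossible.

So there are three factors. If every $N_j$ is $1$, they are of type $A_1$, and
\eqref{eq:sum} gives $\frg\cong D(2,1;\alpha)$.

If $N_1\geq 2$, the tuples $(d,1,0)$ and $(d,0,1)$ with $0<d<N_1$ show that
$N_1=2$ and $c_2=c_3=-c_1$. If also $N_2\geq 2$, we would have $c_3=-c_2$. Hence
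$N_2=N_3=1$. Then $L(\lambda_1)$ is symplectic with $N_1=2$, so it is the natural
module for $C_n$, and $\frg\cong\osp(4|2n)$.

\subsubsection{Two factors}
If $N_1,N_2\geq 2$, then \eqref{eq:tuples} gives $N_1=N_2=2$ and $c_2=-c_1$. Up to
the isomorphisms in low rank and triality, the self-dual modules with $N=2$ are
the natural orthogonal and symplectic ones. As $V$ is symplectic, $\frg$ is
orthosymplectic.

There remains the case $N_2=1$. Then the second factor is $A_1$, $L(\lambda_1)$
is orthogonal, and $c_2=-N_1c_1$, so $p\nmid N_1$. Let $\nu\neq-\lambda_1$ be a
weight of $L(\lambda_1)$ which is not close to $\lambda_1$. Then $\nu+\lambda_2$
is not close to $\pm\lambda$, so $p$ divides $d_1(\nu)$. In particular, $p$
divides every integer $d$ with $m_1<d<N_1$. The possibilities are:
\begin{itemize}
\item $m_1=1$ and $N_1=2$. Then $\frg\cong\osp(r|2)$ for some $r\geq 5$.
\item $m_1=2$, $N_1=3$ and $p\neq 3$. This is the spin module for $B_3$, and
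$\frg\cong F(4)$.
\item $m_1=2$, $N_1=4$ and $p=3$. Then $L(\lambda_1)$ is the spin module for
$B_4$, $L(\omega_4)$ for $F_4$, or $L(\omega_2)$ for $C_n$ with $n\geq 3$. In the
last case $n=3$, as otherwise we could take $\nu=\epsilon_3+\epsilon_4$, of depth
$2$. We get $\mathfrak{el}(5;3)$, $\frg(8,3)$ and $\frg(4,3)$.
\item $m_1=3$. The first factor is $G_2$, and $\frg$ is $G(3)$ if $p>3$, and
$\frg(2,3)$ if $p=3$.
\end{itemize}

\medskip

We have proved:

\begin{proposition}\label{pr:irred}
Let $\frg$ be a simple algebraic Lie superalgebra whose odd part is a nonzero
irreducible $\frg\subo$-module. Then $\frg$ is isomorphic to $\osp(m|2n)$,
$\psq(n)$, $D(2,1;\alpha)$, $G(3)$, $F(4)$, or a superalgebra in Table
\ref{ta:exc} other than $\frg(3,3)$.
\end{proposition}

\section{Prolongations}\label{se:prol}

Let $R\subseteq GL(E)$ be a closed connected irreducible subgroup containing the
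scalars, and let $R'$ be its derived group. In view of \eqref{eq:skew}, we need to
know when the $R$-module
\[
\frr^{(1)}=\{x\in\Hom(E,\frr): x(a)a=0\ \text{for any}\ a\in E\}
\]
is nonzero. Assume that it is. Note that $x(a)b=-x(b)a$ for $x\in\frr^{(1)}$.

\subsection{A bound for the highest weight}\label{ss:bound}
The subspace $\{x(v):x\in\frr^{(1)}\}$ of $\frr$ is nonzero and $B$-invariant.
Since $Bv'$ spans $E$, this subspace does not annihilate $v'$. From
$x(v)v'=-x(v')v$ we get $\frr v\cap\frr v'\neq 0$. Therefore $\lambda-w_0\lambda$
is a sum of at most two roots.

Hence there are at most two factors. Pairing with the highest coroots, and using
Table \ref{ta:level}, we are left with these cases, up to diagram automorphisms:
\begin{itemize}
\item two factors, both of level one;
\item one factor of level two, with $\lambda-w_0\lambda=2\theta$, so that
$\lambda=\theta$, or $\lambda=2\omega_1$ in type $A$;
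\item one factor of level one, with $N\leq 2m$. Here $E$ is a natural module for
a classical group, $L(\omega_2)$ for $A_n$ ($n\geq 4$) or $C_n$ ($n\geq 3$), a spin
module for $B_3$, $B_4$ or $D_5$, or the module in Table \ref{ta:level} for $E_6$,
$F_4$ or $G_2$.
\end{itemize}
In all cases $\lambda$ is restricted, and $|\langle\nu,\alpha^\vee\rangle|<p$ for
any weight $\nu$ of $E$ and any root $\alpha$. (Recall that $\lambda=\theta$ does
not occur for $G_2$ if $p=3$.)

\subsection{Lowest weight vectors}
Let $x\in\frr^{(1)}$ be a $B^-$-eigenvector of weight $-\mu$, so that $\mu$ is
dominant, and put $z=x(v)$. Since $B^-v$ spans $E$, the vector $x$ is determined
by $z$ and $\mu$, and $x(E)$ lies in the $R$-module generated by $z$. Moreover,
\begin{equation}\label{eq:z}
zv=0,\qquad zE=x(E)v\subseteq\frr v .
\end{equation}
The weight $\lambda-\mu$ of $z$ is either $0$ or a root $\beta$.

\subsubsection{}\label{sss:zero}
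Assume that $\mu=\lambda$. Then $z=h\in\Lie T$ satisfies \eqref{eq:h}, as in
\ref{ss:h}. Since $h\neq 0$, some simple root has $\alpha(h)\neq 0$. By
\eqref{eq:z}, $h$ vanishes on any weight which is not close to $\lambda$.

If the level were two, the weights $\lambda-2\theta$ and (if $\alpha\neq\theta$)
$\lambda-\alpha-\theta$ would give $\alpha(h)=0$. So the levels are one, and
\eqref{eq:depth} applies.

With two factors, $c_1d_1+c_2d_2=0$ for all $1\leq d_j\leq N_j$. Hence
$c_2=-c_1$ and $N_1=N_2=1$, so $E$ is the tensor product of two natural modules of
type $A$. With one factor, $p$ divides every $d$ with $m<d\leq N$. Hence $E$ is a
natural module of type $A$ or $C$, or else $p=3$ and $E$ is the spin module for
$B_3$. In each case $\bF h$, and hence $\bF x$, is unique.

\subsubsection{}
Assume from now on that $z=e_\beta$. Then there is only one factor. For if
$E=E_1\otimes E_2$ and $\beta$ is a root of the first factor, then
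$x(E)\subseteq\frgl(E_1)\otimes 1$. Writing $v=v_1\otimes v_2$, \eqref{eq:z} would
give $e_\beta E_1\otimes E_2\subseteq E_1\otimes v_2$, which is false.

\subsubsection{}
If $\beta>0$, then $\mu$ is a dominant weight below $\lambda$, so $\lambda$ is not
minuscule. By \ref{ss:bound}, either $\lambda=2\omega_1$ and $\mu=\omega_2$ in
type $A$, or $\lambda$ is a dominant root.

In the last case $\mu=0$ on $R'$. The only alternative is $\lambda=\theta$ with
$\mu$ the short dominant root. But then $e_\beta v'$ would be a nonzero vector of
weight $-\mu$, which is not close to $\theta$, against \eqref{eq:z}.

\subsubsection{}
Let $\beta=-\gamma<0$. Then $\gamma\perp\lambda$, because $e_\beta v=0$. Let $\Psi$
be the component containing $\gamma$ of the root system $\Phi\cap\lambda^\perp$.
Since $\lambda+\gamma$ is dominant, $\gamma$ is a dominant root of $\Psi$.

The subspace $\frr v$ is invariant under the Weyl group of $\Psi$. So by
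\eqref{eq:z}, $e_{\gamma'}$ and $e_{-\gamma'}$ annihilate $E/\frr v$ for any
conjugate $\gamma'$ of $\gamma$ under this group. Their bracket annihilates it
too. Hence \emph{any weight which is not close to $\lambda$ is orthogonal to
$\Psi$}.

Leave aside the natural modules for the special linear and orthogonal groups,
and go through the rest of the list in \ref{ss:bound}.
\begin{itemize}
\item For $\lambda=\theta$, the weight $\gamma$ gives a contradiction. For
$\lambda=2\omega_1$ in type $A$, the weight $2\epsilon_2$ does.
\item For $L(\omega_2)$ in type $A_n$, and for $D_5$ and $E_6$, the weight
$w_0\lambda$ is not close to $\lambda$. In the last two cases
$\Phi\cap\lambda^\perp$ is irreducible and not orthogonal to $w_0\lambda$. In the
first case we get $\gamma=\alpha_1$ and $\mu=2\omega_1$.
\item For $L(\omega_2)$ in type $C_n$, and for $F_4$, let $\alpha$ be the marked
root. The weight $\alpha-\lambda$ has depth $3$, so it is not close to $\lambda$.
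It is not orthogonal to $\Psi$, a contradiction.
\item For $B_3$, $B_4$ and $G_2$, the system $\Phi\cap\lambda^\perp$ is of type $A$,
and its highest root $\gamma$ has $\langle\gamma,\alpha^\vee\rangle\leq-2$ for the
marked root $\alpha$. So $\lambda+\gamma$ is not dominant.
\item For the natural module of $C_n$ we have $x(E)\subseteq\frsp(E)$. Then
$\langle x(a)b,c\rangle$ is skew in $a,b$ and symmetric in $b,c$, so $x=0$.
\end{itemize}

\begin{proposition}\label{pr:prol}
If $\frr^{(1)}\neq 0$, then one of the following holds.
\begin{enumerate}
\item[(a)] $R=GL(E)$. Any nonzero proper submodule of
$\frr^{(1)}=\Lambda^2E^*\otimes E$ is either the kernel of the divergence, or the
copy of $E^*$ given by $x(a)b=\langle x,a\rangle b-\langle x,b\rangle a$.
\item[(b)] $R'=SO(E)$ with $\dim E\geq 4$, and $\frr^{(1)}=\Lambda^3E$ takes its
values in $\frso(E)$.
\item[(c)] $E=\Mat_{m\times n}$ with $2\leq m\leq n$ and $n\geq 3$, $R$ is the
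image of $GL_m\times GL_n$, and $\frr^{(1)}=\Mat_{n\times m}$, with
$x(a)b=axb-bxa$.
\item[(d)] $R'=Sp(E)$ with $\dim E\geq 4$, and $\frr^{(1)}=E$, with
$x(a)b=\langle x,b\rangle a+\langle a,b\rangle x-\langle x,a\rangle b$.
\item[(e)] $R$ is the image of $GL_n$ acting on the symmetric $(n\geq 3)$ or the
skew $(n\geq 5)$ matrices. Then $\frr^{(1)}$ consists of the skew, respectively
symmetric, matrices, and $x(a)$ is the action of $ax\in\frgl_n$.
\item[(f)] $p=3$, $R'=Spin_7$, $\dim E=8$, and $\frr^{(1)}\cong E$ takes its
values in $\frso_7$.
\item[(g)] $\lambda$ is a dominant root, and $\frr^{(1)}=\bF x$ for an injective
homomorphism of $R'$-modules $x:E\rightarrow\Lie R'$.
\end{enumerate}
In cases \textup{(c)--(g)} the module $\frr^{(1)}$ is irreducible.
\end{proposition}
\begin{proof}
The list of groups has been obtained above. In cases (c)--(g), $\frr^{(1)}$ has a
unique line of $B^-$-eigenvectors, and $\mu$ is zero, minuscule, or $2\omega_1$ in
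type $A$. The vectors of minimal weight are $B^-$-eigenvectors, so all the weights
are $\geq-\mu$. By (W3), $\frr^{(1)}$ is completely reducible, and hence
irreducible. The formulas in (c)--(e) define nonzero submodules, so they give all
of $\frr^{(1)}$.

If $R'$ preserves a nondegenerate symmetric form $q$, write $x(a)$ as a scalar
$\phi(a)$ plus a skew operator. Then $0=q(x(a)a,a)=\phi(a)q(a,a)$, so $\phi=0$, and
$q(x(a)b,c)$ is alternating. This completes (b) and (f).

In (a), use the notation of $W(n)$. The kernel of the divergence is spanned by the
elements $\xi_i\xi_j\partial_k$ and $\xi_i(\xi_j\partial_j-\xi_k\partial_k)$, with
$i,j,k$ distinct. It is generated by any $\xi_i\xi_j\partial_k$, and the quotient
by it is the irreducible module $E^*$. A submodule which contains no
$\xi_i\xi_j\partial_k$ has only the weights of $E^*$. By (W3) and the uniqueness in
\ref{sss:zero}, it is then the given copy of $E^*$.
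\end{proof}

\section{Superalgebras with reducible odd part}\label{se:red}

\subsection{Reduction to the graded case}
Let $\frg$ be simple, with an integrating group $G$ which acts reducibly on $V$.
Take a maximal $G$-submodule $U$. Its filtration is $G$-invariant, and $G$ acts on
$\gr\frg$ through its image $\bar G$ in $GL(E)$. Put $R=\bF^\times\bar G$. Then
$\frg^0\subseteq\Lie\bar G$, and $\frg^1$ is a nonzero submodule of $\frr^{(1)}$, so
Proposition \ref{pr:prol} applies.

We will say that $\frg$ \emph{is graded} if it is isomorphic to $\gr\frg$. In that
case $\frg^0=[E,\frg^1]$, because $E\oplus[E,\frg^1]\oplus\frg^1\oplus\cdots$ is an
ideal.

\subsubsection{}\label{sss:scalars}
If $\bar G$ contains the scalars, then $\frg$ is graded, since a one dimensional
torus of $G$ acts with different weights on the spaces $\frg^i$. This happens
whenever $\frg^0\not\subseteq\Lie R'$. Hence, if $[E,\frg^1]\subseteq\Lie R'$, then
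$\frg^0\subseteq\Lie R'$.

\subsubsection{}\label{sss:split}
Assume that $\frg^2=0$ and $\Hom_{\frg^0}(E,\frg^1)=0$. Then $G\cong\bar G$. If
moreover the $G$-module $U$ has a complement in $V$, then $\frg$ is graded.

Indeed, $\frg\subo=\frg^0$ and $U=\frg^1$. An element $g$ in the kernel of
$G\rightarrow\bar G$ acts trivially on $\gr\frg$, so $g-1$ induces a
$\frg^0$-homomorphism $E\rightarrow\frg^1$, and $g=1$. The same argument shows that
the differential is injective. The last assertion follows from Proposition
\ref{pr:basic}(1).

\subsection{Short filtrations}
We start with the cases other than (a) and (b). For $y\in\frg^2$ we have
$y(a)\in\frg^1$ and $y(a)(a)=0$, by \eqref{eq:skew}.

\subsubsection{Case \textup{(c)}}
We include here, as $m=1$, case (a) with $\frg^1=E^*$ and $\dim E\geq 3$.

For $y\in\frg^2$ we get $a\,y(a)=c(a)1_m$ and $y(a)a=c(a)1_n$, for a quadratic form
$c$. As $n\geq 3$, $c$ vanishes on the matrices of rank at most $2$, so $c=0$. A
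generic $a$ has rank $m$, so $y(a)a=0$ gives $y=0$. Thus $\frg^2=0$.

Now $\frg^0$ contains $\frsl_n$, whose natural module is not self-dual. So
\ref{sss:split} and (W3) show that $\frg$ is graded, and
$\frg=E\oplus[E,\frg^1]\oplus\frg^1\cong\psl(m|n)$.

\subsubsection{Case \textup{(d)}}
Here $x(a)=0$ only if $x=0$ or $a=0$, so $\frg^2=0$. As
$[E,\frg^1]\not\subseteq\frsp(E)$, $\frg$ is graded by \ref{sss:scalars}. Hence
$\frg\cong\osp(2|2n)$, where $2n=\dim E$.

\subsubsection{Case \textup{(e)}}
For $y\in\frg^2$ we get $a\,y(a)=0$. This gives $y=0$ if a generic $a$ is
invertible. Otherwise $E$ consists of the skew matrices of odd size, and $y(E)$ is
a space of symmetric matrices of rank at most $1$. Then $y(a)=\phi(a)uu^t$ for a
vector $u$ and a linear form $\phi$, with $\phi(a)au=0$ for all $a$. Again $y=0$.

By \ref{sss:split} and (W3), $\frg$ is graded, and $\frg\cong\spe(n)$.

\subsubsection{Case \textup{(g)}}
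Here $\frg^2=0$, since $x$ is injective. If $\frg$ were graded, $\frg^0=x(E)$ would
annihilate $x$, and $E\oplus\frg^0$ would be a proper ideal.

So $\frg$ is not graded. By \ref{sss:split}, $G$ is reductive and $V$ is a nonsplit
extension of $E$ by a one dimensional module. By \ref{sss:scalars}, $G$ is
semisimple. Hence $V$ is generated by a highest weight vector whose weight is a
root, and \ref{sss:queer} gives $\frg\cong\psq(n)$.

\subsubsection{Case \textup{(f)}}
Here $\frg^0=\frso_7$, by \ref{sss:scalars}. Identify $\frg^1$ with $E$, and let $q$
be the invariant form on $E$. By (W1) there is, up to scalars, only one
homomorphism $E\otimes E\rightarrow\frso_7$. So we may assume that
$\operatorname{tr}(x(a)s)=q(sa,x)$ for $s\in\frso_7$. For nonisotropic $a$ we have
$\frso_7\,a=a^\perp$, and hence $x(a)=0$ only if $x\in\bF a$. Therefore any
$y\in\frg^2$ is a scalar map $E\rightarrow\frg^1$. It follows that
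$\dim\frg^2\leq 1$ and $\frg^3=0$. Write $\frg_{(2)}=\bF y$, where $y$ may be zero.

Take a torus of $G$ that maps onto a maximal torus of $Spin_7$. Its weights on $V$
are the eight spin weights, each with multiplicity two, and the root spaces of
$\frg\subo$ are one dimensional. Let $e,f\in\frg\subo$ be root vectors for $\alpha$
and $-\alpha$, with $[[e,f],e]=2e$ and $[[e,f],f]=-2f$. On $V$ we have $e^2=f^2=0$,
so $efe=e$ and $fef=f$. Thus $ef$ and $fe$ are orthogonal idempotents, and $[e,f]$
is diagonalizable. Hence $[e,f]$ acts on each weight space $V_\nu$ as the scalar
$\langle\nu,\alpha^\vee\rangle$.

So the root vectors generate a subalgebra $\frs$ whose zero weight space acts by
scalars on each $V_\nu$, and $\frg\subo=\frs\oplus\bF y$. Take
$u\in V_\nu\setminus U$ and $u'\in V_{-\nu}$, and write $[u,u']=s+cy$ with
$s\in\frs$. Since $[u,u]=0$, we have $[s+cy,u]=0$. But $[s,u]\in\bF u$, while
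$[y,u]$ is a nonzero element of $U$ if $y\neq 0$. Thus $cy=0$. These vectors $u$
span $V_\nu$, so $[V,V]\subseteq\frs$ and $y=0$.

Finally, a vector in $V_\lambda\setminus U$ generates a $\frg\subo$-submodule whose
$\lambda$-weight space is one dimensional. This submodule is proper, and it maps
onto $E$. By Proposition \ref{pr:basic}(1), $\frg$ is graded, so it is equal to
$E\oplus\frso_7\oplus\frr^{(1)}$. The superalgebra $\frg(3,3)$ has this form too,
again by Proposition \ref{pr:basic}(1). Hence $\frg\cong\frg(3,3)$.

\subsection{The Cartan series}
Let $n=\dim E$. Since $\frg/\frg_{(0)}$ is odd, the coinduced algebra
$\Hom_{\mathcal U(\frg_{(0)})}(\mathcal U(\frg),\bF)$ is a Grassmann algebra
$\Lambda$ on $n$ generators. The action on it embeds $\frg$ in $W(n)$ as a
transitive subalgebra, with isotropy subalgebra $\frg_{(0)}$ at the origin (see
\cite{GS64,Sch79}).

A module of tensor fields maps to the module coinduced from its fiber at the
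origin. This map is injective by transitivity, and hence bijective by dimension.
Therefore, evaluation at the origin is a bijection from the $\frg$-invariant
tensor fields onto the $\frg^0$-invariant tensors.

\subsubsection{Case \textup{(a)}}
Denote by $W^i$ and $S^i$ the components of degree $i$ of $W(n)$ and $S(n)$. It
remains to consider $\frg^1=W^1$ ($n\geq 2$) and $\frg^1=S^1$ ($n\geq 3$).

For a set of indices $I$ with $|I|\geq 3$, distinct $a,b\in I$, and $j\notin I$,
\[
[\xi_a(\xi_b\partial_b-\xi_j\partial_j),\,\xi_{I\setminus\{a\}}\partial_j]
=\pm 2\,\xi_I\partial_j .
\]
Also, $\xi_I\partial_j$ generates the $\frsl_n$-module $S^{|I|-1}$. So in both cases
$\gr\frg\supseteq S(n)$.

If $\frg^1=W^1$, then $\frg^0=\frgl_n$, and $\frg$ is graded by \ref{sss:scalars}.
Take $Y\in W^1$ with divergence $\xi_j$, and $j\notin I$. Then
$[\xi_I\partial_j,Y]$ has divergence $\pm\xi_I$. Hence $\frg\cong W(n)$.

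If $\frg^1=S^1$, then $\frg^0=\frsl_n$ by \ref{sss:scalars}. So $\frg$ preserves an
even volume form $f\,\mathrm{vol}$ with $f(0)=1$. For even $r\geq 2$ and
$X\in W^r$, the substitution $\xi_i\mapsto\xi_i+X(\xi_i)$ changes $f$ by $\pm\dv X$
plus terms of higher degree. Since $\dv W^r=\Lambda^r$ for $r<n$, we may assume that
$f=1+c\,\xi_1\cdots\xi_n$, where $c=0$ if $n$ is odd. After rescaling, $c$ is $0$
or $1$. Thus $\frg$ is contained in $S(n)$ or $\tilde S(n)$, and equality holds by
dimension.

\subsubsection{Case \textup{(b)}}
The $SO_n$-modules $\Lambda^kE$ are irreducible, except for $2k=n$, when there are
two irreducible summands.

So $\frg^1=\Lambda^3E$, unless $n=6$ and $\frg^1$ is one of the two summands. In
the latter case $\frg^2=0$, because $\frg^2\subseteq\Lambda^4E$ and
$[E,\Lambda^4E]=\Lambda^3E$. Then $\frg$ is graded by \ref{sss:split} and (W3), and
$\frg\cong\spe(4)$.

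Let $\frg^1=\Lambda^3E$. By \ref{sss:scalars}, $\frg^0=\frso_n$. The Poisson bracket
of $\xi_a\xi_b\xi_c$ and $\xi_c\xi_J$ is a nonzero multiple of $\xi_a\xi_b\xi_J$
whenever all the indices are distinct. Hence $\gr\frg\supseteq H(n)$.

Now $\frg$ preserves an even $2$-form $\varpi$ whose value at the origin is
$\varpi_0$. The form $d\varpi$ is invariant, and it vanishes at the origin because
its coefficients are odd. So $d\varpi=0$. The lowest homogeneous term of
$\varpi-\varpi_0$ is closed, and hence equal to $\sum d\eta_i\,d\xi_i$ for odd
elements $\eta_i$ of degree at least $3$. The substitution
$\xi_i\mapsto\xi_i-\frac12\eta_i$ removes it. After finitely many steps
$\varpi=\varpi_0$. As $\frg=[\frg,\frg]$, we get $\frg\subseteq H(n)$, and equality
holds by dimension.

\medskip

The next result collects the conclusions of this section:

\begin{proposition}\label{pr:red}
Let $\frg$ be a simple Lie superalgebra with an integrating group that acts
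reducibly on the odd part. Then $\frg$ is isomorphic to $\psl(m|n)$,
$\osp(2|2n)$, $\spe(n)$, $\psq(n)$, $W(n)$, $S(n)$, $\tilde S(n)$, $H(n)$, or, if
$p=3$, to $\frg(3,3)$.
\end{proposition}

\section{The classification and algebraic supergroups}

\begin{theorem}\label{th:main}
Let $\frg$ be a finite dimensional simple Lie superalgebra with nonzero odd part,
over an algebraically closed field of characteristic $p\geq 3$. Then $\frg$ is
algebraic if and only if it is isomorphic to one of the following:
\begin{enumerate}
\item $\psl(m|n)$, $\osp(m|2n)$, $\spe(n)$, $\psq(n)$ or $D(2,1;\alpha)$, with the
parameters in \eqref{eq:classical};
\item $W(n)$, $S(n)$, $\tilde S(n)$ or $H(n)$, with the parameters in
\eqref{eq:cartan};
\item $G(3)$ or $F(4)$, if $p\geq 5$;
\item $\mathfrak{brj}(2;5)$ or $\mathfrak{el}(5;5)$, if $p=5$;
\item $\frg(1,6)$, $\frg(2,6)$, $\frg(3,6)$, $\frg(4,6)$, $\frg(6,6)$,
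$\frg(8,6)$, $\frg(2,3)$, $\frg(3,3)$, $\frg(4,3)$, $\frg(8,3)$ or
$\mathfrak{el}(5;3)$, if $p=3$.
\end{enumerate}
\end{theorem}
\begin{proof}
These superalgebras are simple and algebraic by Proposition \ref{pr:exist}.
Conversely, if $\frg$ is algebraic, Proposition \ref{pr:basic}(2) shows that either
Proposition \ref{pr:irred} or Proposition \ref{pr:red} applies.
\end{proof}

The list contains the usual repetitions in low dimension, such as
$W(2)\cong\psl(1|2)$ and $H(4)\cong\psl(2|2)$.

\begin{corollary}\label{co:groups}
Over an algebraically closed field of odd characteristic, a simple Lie
superalgebra with nonzero odd part is a composition factor of the Lie superalgebra
of a smooth affine algebraic supergroup if and only if it appears in Theorem
\ref{th:main}.
\end{corollary}
\begin{proof}
Let $\mathfrak G$ be the Lie superalgebra of such a supergroup, and let $G$ be the
identity component of its even subgroup, so that $\mathfrak G\subo=\Lie G$.

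Let $\fra\neq 0$ be a $G$-invariant subalgebra of $\mathfrak G$. If $\fra$ is not
perfect, then $[\fra,\fra]$ is an invariant proper ideal with abelian quotient. If
$\fra$ is perfect, it has only finitely many maximal ideals, because the quotient by
an intersection of several of them is the product of the simple quotients. The
connected group $G$ fixes each of these ideals.

Hence $\mathfrak G$ has a $G$-invariant subnormal series whose factors are abelian
or simple. The image of $G$ is an integrating group for each simple factor. By the
Jordan-H\"older theorem, every simple composition factor of $\mathfrak G$ is
algebraic.

Conversely, if $G$ is an integrating group for $\frg=\frg\subo\oplus V$, then
$(G,V)$ is a Harish-Chandra pair. By \cite{Mas12} it comes from an algebraic
supergroup, whose Lie superalgebra $\Lie G\oplus V$ contains $\frg$ as an ideal.
\end{proof}

\begin{corollary}
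Over an algebraically closed field of odd characteristic, any finite dimensional
simple Lie superalgebra with nonzero odd part and smooth automorphism group scheme
appears in Theorem \ref{th:main}.
\end{corollary}
\begin{proof}
The Lie algebra of the automorphism group scheme is $\Der(\frg)\subo$, which
contains $\ad\frg\subo$.
\end{proof}

\begin{remark}
The Cheng-Kac superalgebras show how integrability fails outside this list. Let
$Z=\bF[t]/(t^p)$, $\delta=\frac{d}{dt}$, and let $J=JCK(Z,\delta)$ be the Cheng-Kac
Jordan superalgebra. In the notation of \cite{BEM11}, the inner derivation
$D(x,x)$ acts on $Z$ as $-2\delta$. So it does not preserve the radical of
$J\subo$, and it is not tangent to the group of automorphisms of $J$. The
classification of the simple Lie superalgebras with inner derivations of this kind
is the part of the modular problem that Theorem \ref{th:main} leaves open.
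\end{remark}

\end{document}
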